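\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\bd}{\bar d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}

\title{Low-degree indistinguishability and polynomial statistics\\ (estimates in total variation distance)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textbf{Abstract} Let $P$ be a law on $\R^n$ whose degree $D$ advantage over the standard Gaussian law is at most $\delta$. We prove that, after a small Gaussian noise, every polynomial of degree at most $D^c$ has the same distribution under both laws, up to $\delta/2+D^{-c}$ in total variation. Here $c>0$ is an absolute constant. The same bound holds for the joint law of $D^c$ polynomials, if their values are read with $D^c$ bits or if their normalized Malliavin determinant has mean at least $\exp(-D^c)$. The estimates do not depend on $n$ and require no symmetry. This establishes the prediction of the Gaussian low-degree heuristic for arbitrary tests based on such statistics. Hsieh, Kane, Kothari, Li, Mohanty and Tiegel had obtained it for symmetric statistics of small degree and for subgraph statistics of constant size. The main step transfers non-degeneracy from the Gaussian law to $P$ by means of polynomial identities.

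\tableofcontents

\section{Introduction}

Suppose that a probability $P$ on $\R^n$ cannot be told apart from the standard Gaussian measure $\gamma$ by the \emph{expectation} of any polynomial of degree $D$. We ask whether it can be told apart by the \emph{law} of some polynomials of lower degree. The question comes from the low-degree heuristic for hypothesis testing, for which we refer to Hopkins \cite{Hop} and to Kunisky, Wein and Bandeira \cite{KWB}. The heuristic predicts that closeness of low-degree moments, together with some noise, defeats all efficient tests. Several general formulations of it are false \cite{HW,BHJK}, so one wants to know which tests are really excluded. Hsieh, Kane, Kothari, Li, Mohanty and Tiegel \cite{HKK} answered this for particular polynomial statistics. We treat general ones.

Our starting point is the regularization lemma of Bally and Qin \cite[Lemma 3.5]{BQ}, which goes back to \cite{BCP}. To handle measurable test functions of an Euler scheme, they do not prove that the scheme is non-degenerate. They localize on its Malliavin determinant and borrow the non-degeneracy from the exact process. We give $P$ the role of the scheme and $\gamma$ the role of the exact process. In \cite{BQ} the two determinants are compared through a coupling. No coupling is available here, and we replace it by polynomial identities.

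The argument is divided into an abstract part (Sections 2 and 3) and its application to polynomial maps (Sections 4 to 6). We now describe the results more precisely. Section 2 deals with probabilities $P$ which have moments of order $D$ and satisfy
\[
M(D,\delta)\qquad |\E_Pq-\E_\gamma q|\le\delta\,(\Var_\gamma q)^{1/2}\quad\text{for every real polynomial $q$ of degree at most }D.
\]
The best $\delta$ is the degree $D$ advantage, and $1+\delta^2$ is the squared norm of the low-degree likelihood ratio. We show that smooth functions which solve a system of polynomial equations can be replaced by polynomials which still solve it \emph{under $P$}. Both the error and the probability of failure are exponentially small (\textbf{Proposition \ref{transfer}}). Section 3 constructs the localization functions needed to apply this.

In Section 4 we take independent $Y\sim P$ and $Z\sim\gamma$, and we put $Y_\sigma=\sqrt{1-\sigma^2}\,Y+\sigma Z$. We consider a polynomial map $F:\R^n\to\R^m$ of degree at most $d$, with Malliavin covariance matrix $\Gamma_F=(\langle\nabla F_i,\nabla F_j\rangle)_{i,j}$. For some $B\ge1$ we assume
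\[
N(B)\qquad \E_\gamma F_l^2\le1\quad(1\le l\le m),\qquad \E_\gamma\det\Gamma_F\ge e^{-B}.
\]
This condition involves only $\gamma$. It is a quantitative form of the criterion of \cite{NNP} for $F(Z)$ to have a density. Our main result (\textbf{Theorem \ref{main}}) gives an absolute constant $C$ such that
\[
D\ge\Big(\frac{2mdB(1+\delta)}{\sigma\eps}\Big)^C\quad\Longrightarrow\quad d_{TV}(F(Y_\sigma),F(Z))\le\frac\delta2+\eps ,
\]
where $d_{TV}$ is the supremum over Borel sets. Hypothesis $N(B)$ is unnecessary when $m=1$. It is also unnecessary when the test reads $b$ bits of each $F_l$, and then $b$ replaces $B$ (\textbf{Corollary \ref{cor}}). If $\delta$ is merely bounded, the theorem still excludes tests whose two error probabilities tend to zero.

We compare this with earlier work. In the Gaussian setting, \cite{HKK} treats permutation invariant $P$ and two kinds of statistics: symmetric polynomials of degree $O(\log n/\log\log n)$, and subgraph statistics of constant size. We need no invariance of $P$ or of $F$, and both the degree and the number of statistics may be powers of $D$. Both kinds of statistics satisfy $N(1)$ (Section \ref{examples}). Chen and Li \cite{CL} treat a different class of tests, those based on eigenvalues. Signs of polynomials are studied under moment matching in \cite{K1}, for specific pseudorandom generators in \cite{K2,OST,KM,YZ}, and for a specific testing problem in \cite{DKLP}. These results concern thresholds and do not give total variation bounds. One cannot argue with the moments of $F$ alone, since even the cube of a Gaussian variable is not determined by its moments \cite{Berg}.

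The result has three limitations. The exponent $C$ is large, and we do not claim better rates than \cite{HKK} in the cases treated there. The reference measure is Gaussian. Finally, for $m\ge2$ and infinite precision, we do not know whether the dependence on $B$ can be removed.

\section{Transfer of polynomial identities: Abstract framework}

\subsection{Notations and classical inequalities}

In Sections 2 and 3 we work on $\R^N$. We write $\|\cdot\|_p$ for the norm of $L^p(\gamma)$ or $L^p(\gamma\otimes\gamma)$. The letter $C$ denotes absolute constants, and no estimate depends on $N$. We use three known results.

\begin{itemize}
\item[(G1)] (Hypercontractivity, see \cite[Chapter 5]{Jan}.) If $Q$ is a polynomial of degree at most $k$ and $p\ge2$, then $\|Q\|_p\le p^{k/2}\|Q\|_2$. By Minkowski's inequality this also holds when $Q$ takes values in a Hilbert space.
\item[(G2)] (Carbery and Wright \cite{CW}.) If $Q\neq0$ is a real polynomial of degree at most $k$, then $\gamma(|Q|\le t\|Q\|_2)\le Ckt^{1/k}$ for all $t>0$.
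\item[(G3)] (Weissler \cite{Wei}.) Let $T_z$ multiply the Hermite component of degree $j$ by $z^j$. If $z\in\mathbb C$ satisfies $6|\operatorname{Im}z|\le\sqrt7\,(1-|z|^2)$, then $T_z$ is a contraction of $L^8(\gamma;\mathbb C)$.
\end{itemize}

Applying $M(D,\delta)$ to $q^2$ gives
\begin{equation}\label{basic}
\E_P|q|\le(\E_Pq^2)^{1/2}\le(1+\delta)\|q\|_4\qquad\text{if }\deg q\le D/2 .
\end{equation}
Moreover $M(D,\delta)$ passes from $P$ to its product with a standard Gaussian measure, because integrating out the new variables increases neither the degree nor the variance.

\subsection{Regularization properties}

For $\zeta,\zeta'\in\R^N$ put $\zeta_\theta=\zeta\cos\theta+\zeta'\sin\theta$ and $\zeta'_\theta=-\zeta\sin\theta+\zeta'\cos\theta$. This flow preserves $\gamma\otimes\gamma$. We denote by $\partial_0$ the derivative along it, so that $\partial_0^rf(\zeta,\zeta')=\frac{d^r}{d\theta^r}f(\zeta_\theta)|_{\theta=0}$ for a function $f$ on $\R^N$.

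Let $A\ge1$. A family of $C^\infty$ functions $f_i:\R^N\to[-1,1]$ has property $R(A)$ if there is a measurable $W(\zeta,\zeta')\ge1$ such that
\[
R(A)\qquad \|W\|_p\le Ap\quad(p\ge2),\qquad|\partial_0^rf_i|\le(r^3W)^r\quad(r\ge1).
\]
By the Leibniz formula, a product of $k$ of these functions satisfies the same bound with $kW$ in place of $W$. We call this the product rule. It also holds with $r^2$ in place of $r^3$.

The second step of the next proof uses a conformal map onto a lens, a device employed in \cite{EI}.

\begin{lemma}\label{approx}
For $A,\ell\ge1$ there are $K\le(2A\ell)^C$ and a bounded linear map $\Pi$ from $L^8(\gamma)$ to the polynomials of degree at most $K$ such that $\|f-\Pi f\|_8\le e^{-\ell}$ for every $f$ satisfying $R(A)$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $r=\lceil\ell\rceil$ and $h=1/(64Ar^4)$. We have $\|\partial_0^rf\|_8\le(8Ar^4)^r$. By invariance of the flow, the difference $\sum_{j=0}^r(-1)^j\binom rjf(\zeta_{jh})$ has $L^8$ norm at most $h^r\|\partial_0^rf\|_8\le8^{-r}$. We integrate in $\zeta'$ and use Mehler's formula:
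\[
\Big\|f-\sum_{j=1}^r(-1)^{j+1}\binom rjT_{\cos jh}f\Big\|_8\le8^{-r}\le\tfrac12e^{-\ell}.
\]
All the numbers $\cos jh$ lie in $[0,1-h^2/4]$.

\textbf{Step 2.} For $|u|<1$ let $z(u)=\tanh(\frac13\operatorname{artanh}u)$. If $z=\tanh(x+iv)$ with $|v|<\pi/12$, then
\[
\frac{|\operatorname{Im}z|}{1-|z|^2}=\frac12|\tan2v|<\frac{\sqrt7}6 .
\]
By (G3) and the density of polynomials, $u\mapsto T_{z(u)}f$ is holomorphic with values in $L^8$ and has norm at most $1$. So $T_{z(u)}f=\sum_kb_ku^k$ with $\|b_k\|_8\le1$. Since $z(0)=0$, each $b_k$ is a real polynomial of degree at most $k$, and it depends linearly on $f$.

Every $t\in[0,1-h^2/4]$ equals $z(u)$ for some $u\in[0,1)$ with
\[
1-u\ge\frac{1-u}{1+u}=\Big(\frac{1-t}{1+t}\Big)^3\ge\frac{h^6}{512}.
\]
We define $\Pi f$ by replacing each $T_{\cos jh}f$ in Step 1 by the corresponding sum $\sum_{k\le K}b_ku^k$. The additional error is at most $2^r\cdot512h^{-6}\exp(-Kh^6/512)$. This is less than $\frac12e^{-\ell}$ for some $K\le(2A\ell)^C$.
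\end{proof}

\subsection{The transfer}

Consider a real polynomial $H(\zeta,u)=\sum_{|\alpha|\le R}c_\alpha(\zeta)u^\alpha$, where $u\in\R^k$ and $\deg c_\alpha\le R$. We put $\|H\|=\sum_\alpha\|c_\alpha\|_8$. We call $H$ an \emph{identity of degree $R$} for $f=(f_1,\dots,f_k)$ if $H(\zeta,f(\zeta))=0$ for all $\zeta$.

\begin{proposition}\label{transfer}
For $A,k,R,\ell\ge1$ there are $K\le(2AkR\ell)^C$ and a bounded linear map $\Pi$ from $L^8(\gamma)$ to the polynomials of degree at most $K$ with the following property. Suppose that $f=(f_1,\dots,f_k)$ satisfies $R(A)$, and let $q_i=\Pi f_i$. Then $\|f_i-q_i\|_8\le e^{-\ell}$. Moreover, for every identity $H$ of degree $R$ for $f$ and every $P$ satisfying $M(4K,\delta)$,
\[
P\big(|H(\zeta,q(\zeta))|>e^{-\ell}\|H\|\big)\le(1+\delta)e^{-\ell}.
\]
\end{proposition}

\begin{proof}
Put $U=4k(R+1)^ke^\ell$ and $\eta=e^{-\ell}/(5RU^2(2U)^R)$. The monomials $f^\alpha$ with $1\le|\alpha|\le R$ satisfy $R(AR)$. Lemma \ref{approx} gives polynomials $q_\alpha=\Pi(f^\alpha)$ of degree at most $K$ with $\|q_\alpha-f^\alpha\|_8\le\eta$, where $R\le K\le(2AkR\ell)^C$. For $\alpha=0$ we take $q_\alpha=1$. Let $e_i$ be the unit multi-indices. H\"older's inequality gives
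\[
\|q_{\alpha+e_i}-q_\alpha q_i\|_4\le4\eta\quad(|\alpha|<R),\qquad
\Big\|\sum_\alpha c_\alpha q_\alpha\Big\|_4=\Big\|\sum_\alpha c_\alpha(q_\alpha-f^\alpha)\Big\|_4\le\eta\|H\|.
\]
These polynomials have degree at most $2K$. By \eqref{basic} and Markov's inequality, each of the inequalities
\[
|q_i|\le2U,\qquad\sum_\alpha|c_\alpha|\le U\|H\|,\qquad|q_{\alpha+e_i}-q_\alpha q_i|\le4\eta U,\qquad\Big|\sum_\alpha c_\alpha q_\alpha\Big|\le\eta U\|H\|
\]
fails with $P$-probability at most $(1+\delta)/U$. There are at most $4k(R+1)^k$ of them. When they all hold, induction on $|\alpha|$ gives $|q_\alpha-q^\alpha|\le4\eta U|\alpha|(2U)^{|\alpha|}$. Hence
\[
|H(\zeta,q)|\le\eta U\|H\|\big(1+4UR(2U)^R\big)\le e^{-\ell}\|H\|.\qedhere
\]
\end{proof}

\section{Abstract localization framework}

We need a smooth way to test whether a polynomial dominates its own derivatives. Cutoffs built from ratios of derivatives appear in \cite{K2,OST,KM}, and the use of random circles to bound such ratios is due to Kane \cite{K3}. We prove a version which controls derivatives of all orders at once.

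Let $(R_s)_{s\in\R^m}$ be a group of orthogonal maps of $\R^N$. We assume that its entries are trigonometric polynomials of degree at most $1$ in each $s_i$. For $1\le i\le m$, let $\partial_iQ$ be the derivative of $Q(R_s\zeta,R_s\zeta')$ in $s_i$ at $s=0$. The operators $\partial_0,\dots,\partial_m$ commute and do not increase the total degree. The degree in $\zeta'$ increases by at most one under $\partial_0$, and does not increase under the others.

Fix $\bd\ge1$. A polynomial $Q(\zeta,\zeta')$ with values in a real Hilbert space is \emph{admissible} if its total degree is at most $\bd$ and its degree in $\zeta'$ is at most $1$. We put
\[
[Q](\zeta)=\Big(\int|Q(\zeta,\zeta')|^2\gamma(d\zeta')\Big)^{1/2},\qquad v_r=(\partial_{i_1}\cdots\partial_{i_r}Q)_{i_1,\dots,i_r\in\{0,\dots,m\}} .
\]
Along each flow, $v_r$ is a trigonometric polynomial of degree at most $\bd$. Parseval's identity therefore gives $\|v_r\|_2\le(\bd\sqrt{m+1})^r\|Q\|_2$. For $\lambda>0$ such that $\beta:=\lambda\bd\sqrt{m+1}\le1/4$, we define
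\[
\cN Q(\zeta)=\big(\lambda^rv_r(\zeta,\cdot)\big)_{r\ge1}.
\]
This is a polynomial in $\zeta$ alone, of degree at most $\bd$, with values in a direct sum of $L^2$ spaces. It satisfies $\|\cN Q\|_2\le2\beta\|Q\|_2$. It is again admissible, so $\cN$ can be iterated, with a new variable $\zeta'$ each time.

\begin{lemma}\label{typical}
There is an absolute constant $C_0$ such that the following holds for $0<\eta<1$, $\lambda\le(\eta/(2m\bd))^{C_0}$ and admissible $Q$.

\textbf{(A)} $\gamma(|\cN Q|>\frac12[Q])\le\eta$.

\textbf{(B)} If $Q$ does not depend on $\zeta'$, then $\gamma(\sum_{j\ge0}|\cN^jQ|^2>2|Q|^2)\le\eta$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} A nonzero scalar trigonometric polynomial of degree at most $\bd$ has the form $h(t)=ce^{-i\bd t}\prod_k(e^{it}-z_k)$, with at most $2\bd$ factors. So $|h'/h|\le\bd+\sum_k|e^{it}-z_k|^{-1}$, and the set $\{|h'|>L|h|\}$ has measure at most $C\bd^2/L$ in a period.

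The same bound holds for a vector-valued trigonometric polynomial $v$. Indeed, let $h=\langle\xi,v\rangle$, where $\xi$ is standard Gaussian in the span of the coefficients of $v$. If $|v'(t)|>L|v(t)|$, then $|h'(t)|>L|h(t)|/8$ with probability at least $1/2$, and we apply Fubini's theorem.

We use this along each of the $m+1$ flows. By their invariance,
\[
(\gamma\otimes\gamma)(|v_{r+1}|>L|v_r|)\le Cm^{3/2}\bd^2/L .
\]

\textbf{Step 2.} We also have $|Q|\le L[Q]$ outside probability $L^{-2}$. So for some $L\le(2m\bd/\eta)^C$, the inequalities $|v_r|\le L^{r+1}[Q]$, $0\le r\le\bd$, all hold outside probability $\eta/4$. For $\zeta$ outside a set of measure $\eta/2$, they then hold with probability at least $1/2$ in $\zeta'$. The polynomial $|v_r|^2$ has degree at most $2(r+1)$ in $\zeta'$. For such $\zeta$, (G2) gives
\[
[v_r]\le(C\bd L)^{r+1}[Q]\le(C\bd L)^{2r}[Q],\qquad1\le r\le\bd .
\]
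If $C_0$ is large, it follows that $\sum_{r=1}^{\bd}\lambda^{2r}[v_r]^2\le[Q]^2/8$.

\textbf{Step 3.} By (G2) applied to $[Q]^2$, we have $[Q]\ge(\eta/(C\bd))^{\bd}\|Q\|_2$ outside probability $\eta/4$. For $C_0$ large, Markov's inequality then shows that any variable of $L^2$ norm at most $2(2\beta)^{\bd+1}\|Q\|_2$ is at most $[Q]/4$, outside probability $\eta/2$. This applies to $(\sum_{r>\bd}\lambda^{2r}[v_r]^2)^{1/2}$, and (A) follows.

For (B), we increase $C_0$ and apply (A) with $\eta/(2\bd)$ to $Q,\dots,\cN^{\bd-1}Q$. This gives $|\cN^jQ|\le2^{-j}|Q|$ for all $j\le\bd$, outside probability $\eta/2$. The remainder $(\sum_{j>\bd}|\cN^jQ|^2)^{1/2}$ is covered by the preceding paragraph.
\end{proof}

\subsection{Main consequence}

\begin{proposition}\label{local}
For $0<\eta<1$ there is $\lambda\in[(\eta/(2m\bd))^C,1]$ with the following property. For every admissible $Q\ne0$ there are a polynomial $S(\zeta)>0$ and a variable $W(\zeta,\zeta')\ge1$, with $\|W\|_p\le C\sqrt p/\lambda$ for $p\ge2$, such that:
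\begin{itemize}
\item[i)] $\gamma(S\le3[Q]^2)\ge1-\eta$;
\item[ii)] for $r,k\ge0$ and $i_1,\dots,i_k\in\{1,\dots,m\}$,
\[
[\partial_{i_1}\cdots\partial_{i_k}Q]\le\lambda^{-k}S^{1/2},\qquad|\partial_0^r\partial_{i_1}\cdots\partial_{i_k}Q|\le\lambda^{-k}W^{r+1}S^{1/2};
\]
\item[iii)] $|\partial_0^rS|\le W^rS$ for $r\ge0$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $M(\zeta)=(Q(\zeta,\cdot),\cN Q(\zeta))$, $M^\sharp=(\cN^jM)_{j\ge0}$ and $S=|M^\sharp|^2$. Then $M^\sharp$ and $S$ are polynomials. Lemma \ref{typical}, used with $\eta/2$ for $Q$ and for $M$, gives i).

If $S(\zeta)=0$, then $\theta\mapsto M(\zeta_\theta)$ vanishes to infinite order at $0$ for every $\zeta'$. Taking $\theta=\pi/2$ gives $M=0$, which is impossible. So $S>0$. The first inequality of ii) holds by the definition of $S$.

Let $V_r=(\lambda^k\partial_0^r\partial_{i_1}\cdots\partial_{i_k}Q)$, where $k\ge0$ and the indices range over $\{1,\dots,m\}$. It has degree at most $r+1$ in $\zeta'$, and $[V_r]\le\lambda^{-r}S^{1/2}$. Define $W_1=\sup_{r\ge0}(|V_r|S^{-1/2})^{1/(r+1)}$. By (G1) in the variable $\zeta'$, for $t,p\ge2$,
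\[
(\gamma\otimes\gamma)(W_1>t\sqrt p/\lambda)\le\sum_{r\ge0}t^{-p(r+1)}\le2t^{-p}.
\]
Using this with $2p$ in place of $p$ gives $\|W_1\|_p\le C\sqrt p/\lambda$.

By construction $|\cN M^\sharp|\le|M^\sharp|$ everywhere. Hence $[\partial_0^rM^\sharp]\le\lambda^{-r}S^{1/2}$, and $\partial_0^rM^\sharp$ has degree at most $r$ in $\zeta'$. The same argument bounds the moments of $W_2=\sup_{r\ge1}(|\partial_0^rM^\sharp|S^{-1/2})^{1/r}$. The Leibniz formula gives $|\partial_0^rS|\le(2W_2)^rS$. We take $W=1+W_1+2W_2$.
\end{proof}

\section{Application to polynomial statistics}

\subsection{Hypotheses and main result}

Let $P$ be a probability on $\R^n$ and let $F:\R^n\to\R^m$ be a polynomial map of degree at most $d$. We fix $\sigma\in(0,1]$ and put $\rho=\sqrt{1-\sigma^2}$. As before, $Y_\sigma=\rho Y+\sigma Z$, where $Y\sim P$ and $Z\sim\gamma$ are independent. The hypotheses $M(D,\delta)$ and $N(B)$ were stated in the introduction.

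\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $0<\eps<1$. Suppose that $P$ satisfies $M(D,\delta)$, that $F$ satisfies $N(B)$, and that
\begin{equation}\label{degree}
D\ge\Big(\frac{2mdB(1+\delta)}{\sigma\eps}\Big)^C .
\end{equation}
Then for every Borel function $\varphi:\R^m\to[0,1]$,
\begin{equation}\label{result}
|\E\varphi(F(Y_\sigma))-\E\varphi(F(Z))|\le\delta\,\big(\Var\varphi(F(Z))\big)^{1/2}+\eps .
\end{equation}
In particular $d_{TV}(F(Y_\sigma),F(Z))\le\delta/2+\eps$.
\end{theorem}

Sections 5 and 6 contain the proof. Up to $\eps$, \eqref{result} is the bound one would have if the full $\chi^2$ divergence were at most $\delta^2$. In particular a test of level $\alpha$ based on $F$ has power at most $\alpha+\delta\sqrt\alpha+\eps$.

\begin{corollary}\label{cor}
With a larger absolute constant $C$, the estimate \eqref{result} holds without $N(B)$ in the following two cases.

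\textbf{(A)} $m=1$, and \eqref{degree} holds with $B=1$.

\textbf{(B)} For each $l$ the real line is partitioned into at most $2^b$ intervals, $\varphi(w)$ depends only on the intervals containing $w_1,\dots,w_m$, and \eqref{degree} holds with $B=b\ge1$.
\end{corollary}

\begin{proof}
We discard constant components and normalize the others to have mean $0$ and variance $1$. The Gaussian Poincar\'e inequality gives $\E_\gamma|\nabla F_l|^2\ge1$, which proves (A).

For (B), let $\eps_1=\eps/(10m(1+\delta))$. Let $E_l$ be the set of points within distance $t$ of an endpoint of the $l$-th partition. By (G2), $\gamma(F_l\in E_l)\le\eps_1^2$ for some $t\le1$ with $\log(1/t)\le Cd(b+\log(d/\eps_1))$. By (A), the event $F_l(Y_\sigma)\in E_l$ has probability at most $(2+\delta)\eps_1$.

Define $\tilde F(x,\xi)=F(x)+t\eps_1\xi$ on $\R^{n+m}$. The map $\tilde F/2$ satisfies $N(B)$ with $B=2m\log(2/(t\eps_1))$. So Theorem \ref{main} applies to $\tilde F$ and $P\otimes\gamma$, with error $\eps_1$. We have $\varphi(\tilde F)=\varphi(F)$ unless $F_l\in E_l$ or $|\xi_l|\ge1/\eps_1$ for some $l$. This exception has probability at most $2m\eps_1^2$ for $Z$, and at most $m(3+\delta)\eps_1$ for $Y_\sigma$. It changes the standard deviation in \eqref{result} by at most $\sqrt{2m}\,\eps_1$. The resulting errors add up to at most $\eps$.
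\end{proof}

\begin{remark}
The noise is necessary, and $D$ must grow at least linearly in $m$. Take $n=m$ and let $F$ be the identity. Tchakaloff's theorem gives a law $P$ with $\delta=0$ and at most $\binom{m+D}D$ atoms. For $\sigma=0$ the total variation distance is $1$. For $\sigma=1/10$, the law of $Y_\sigma$ concentrates on $\binom{m+D}D$ balls of radius $\sqrt m/5$. Each has Gaussian measure at most $3^{-m}$. So the distance tends to $1$ if $m\to\infty$ and $D\le m/10$.
\end{remark}

\subsection{Some examples}\label{examples}

\textbf{Example 1 (symmetric statistics).} Let $h_j$ be the orthonormal Hermite polynomials, and let $F_j=n^{-1/2}\sum_ih_j(x_i)$ for $1\le j\le m\le n$. Every symmetric polynomial of degree at most $m$ is a function of $F$. Since $h_j'=\sqrt j\,h_{j-1}$, the Cauchy--Binet formula gives
\[
\E_\gamma\det\Gamma_F=n^{-m}\binom nm(m!)^2\ge1 .
\]
So the theorem covers jointly all symmetric polynomials of degree up to a fixed power of $D$.

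\medskip\noindent\textbf{Example 2 (subgraph counts).} Let the coordinates be the edges of the complete graph on $v\ge m^2(d+1)^2$ vertices. Let $H_1,\dots,H_m$ be pairwise non-isomorphic connected graphs, each with between $1$ and $d$ edges. Put $F_l=n_l^{-1/2}\sum\prod_ex_e$, where the sum runs over the $n_l$ copies of $H_l$ and the product over the edges of the copy.

Take vertex-disjoint copies of $H_1,\dots,H_m$ and mark one edge in each. Consider the minor of the Jacobian of $F$ whose columns are the marked edges. The product of the unmarked edges appears in it with coefficient $\pm\prod_ln_l^{-1/2}$, because the union of the copies determines each of them. The minors are homogeneous, so each multilinear monomial is orthogonal to all their other monomials. By Cauchy--Binet, $\E_\gamma\det\Gamma_F$ is at least the probability that $m$ independent uniform copies are vertex-disjoint. This is at least $1/2$. So $N(1)$ holds, and the theorem controls the joint law of a growing number of counts of growing size.

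\medskip\noindent\textbf{Example 3 (tensor PCA).} In additive Gaussian models the noise is already present. Suppose that we observe $\mu x^{\otimes3}+Z$, with $x$ uniform on $\{-1,1\}^v$. This has the law of $Y_\sigma$ with $\sigma^2=1/2$ and $P$ the law of $\sqrt2\mu x^{\otimes3}+Z$. With $x'$ an independent copy of $x$, the Hermite expansion of the likelihood ratio (see \cite{KWB}) gives
\[
\delta^2=\sum_{k=1}^D\frac{\E(2\mu^2\langle x,x'\rangle^3)^k}{k!}\le\sum_{k\ge1}\big(C\mu^2v^{3/2}\sqrt D\big)^k .
\]
Let $a>0$, $\mu\le v^{-3/4-a}$ and $D=\lfloor v^a\rfloor$. Then $\delta\to0$. For an absolute $c>0$, every test which reads $v^{ca}$ bits, in the sense of Corollary \ref{cor}, of each of $v^{ca}$ polynomials of degree $v^{ca}$ therefore has vanishing advantage.

\section{Localization framework for polynomial maps}

We now assume $N(B)$. A quantity is called \emph{moderate} if it is at most $(2mdB(1+\delta)/(\sigma\eps))^C$ for an absolute $C$.

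We split the noise into $2m$ pieces. Let $\zeta=(y,z^1,\tilde z^1,\dots,z^m,\tilde z^m)\in\R^N$, where $N=(2m+1)n$. Let $R_s$ fix $y$ and send $(z^i,\tilde z^i)$ to $(z^i\cos s_i+\tilde z^i\sin s_i,\,-z^i\sin s_i+\tilde z^i\cos s_i)$. We put
\[
X(\zeta)=\rho y+\frac\sigma{\sqrt m}\sum_{i=1}^mz^i,\qquad G(\zeta,s)=F(X(R_s\zeta)).
\]
From now on $P$ denotes the law of $\zeta$ when $y$ has the original law $P$ and the other components are independent standard Gaussian vectors. It satisfies $M(D,\delta)$. For every fixed $s$,
\begin{equation}\label{laws}
G(\zeta,s)\text{ has the law of $F(Y_\sigma)$ under $P$, and the law of $F(Z)$ under $\gamma$.}
\end{equation}
We will study the solutions $s$ of $G(\zeta,s)=w$.

\subsection{Covariance matrix}

Consider the matrix with rows $1\le l\le m$ and columns $0\le i\le m$ whose entries are $\partial_i(F_l\circ X)$. Explicitly,
\[
\partial_0(F_l\circ X)=\langle\nabla F_l(X(\zeta)),X(\zeta')\rangle,\qquad\partial_i(F_l\circ X)=\frac\sigma{\sqrt m}\langle\nabla F_l(X(\zeta)),\tilde z^i\rangle\quad(i\ge1).
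\]
Let $\Delta_j(\zeta)$ be its minor with rows and columns $1,\dots,j$. Let $Q_j(\zeta,\zeta')$ be the vector formed by $\Delta_j$ and by the minors obtained from it by replacing one column with a column outside $\{1,\dots,j\}$. It has at most $2m^2$ components and is admissible with $\bd=md$. We write $\Delta_j(\zeta,s)=\Delta_j(R_s\zeta)$ and $\Delta=\Delta_m$. Thus $\Delta(\zeta,s)=\det D_sG(\zeta,s)$.

By $N(B)$, the matrix $\Gamma_F$ is invertible almost everywhere. Under $\gamma\otimes\gamma$ and given $X(\zeta)$, the columns are independent centered Gaussian vectors. Their covariance is $\Gamma_F$ for $i=0$ and $\sigma^2\Gamma_F/m$ for $i\ge1$. This has two consequences.

First, $\E_\gamma\Delta^2=(\sigma^2/m)^mm!\,\E_\gamma\det\Gamma_F$. By (G2) there is $\omega\in(0,1)$, with $\log(1/\omega)$ moderate, such that $\gamma(|\Delta|<\omega)\le\eps/3$.

Second, let $M$ be a component of $Q_j$ other than $\Delta_j$. Given $X(\zeta)$ and their $j-1$ common columns, $M$ and $\Delta_j$ are the same nonzero linear form evaluated at two independent columns. So $[M]/|\Delta_j|$ has the law of $|\xi'/\xi|$ or of $\sqrt m/(\sigma|\xi|)$, where $\xi,\xi'$ are independent standard Gaussian variables. Outside probability $\eps/3$, all the ratios $[Q_j]/|\Delta_j|$ are therefore bounded by a moderate number.

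We apply Proposition \ref{local} to each $Q_j$ with $\eta=\eps/(3m)$. It gives $\lambda$, with $1/\lambda$ moderate, and polynomials $S_j>0$. We add the constant $\omega^2$ to $S_m$, which preserves ii) and iii). We denote by $W$ the sum of the $m$ associated variables. By i) and the two consequences above, there is a moderate $L\ge1$ such that
\begin{equation}\label{good}
\gamma(S_j\le L^2\Delta_j^2\text{ for all }j)\ge1-\eps .
\end{equation}
We put
\[
\cU=\{S_j<4L^2\Delta_j^2\text{ for all }j\},\qquad r_0=\frac\lambda{10mL},\qquad\tau=\frac{r_0}{8(3mL)^2},\qquad\omega_0=\frac\omega{4L}.
\]
On $\cU$ we have $|\Delta|\ge2\omega_0$.

\begin{lemma}\label{chart}
Let $\zeta\in\cU$. For $s\in\mathbb C^m$ with $|s|_\infty\le r_0$ we have $|\Delta_j(\zeta,s)-\Delta_j(\zeta)|\le\frac14|\Delta_j(\zeta)|$. Moreover $G(\zeta,\cdot)$ is injective on $[-\tau,\tau]^m$.
\end{lemma}

\begin{proof}
Let $M$ be a component of $Q_j$ which does not use the column $0$. It does not depend on $\zeta'$. Proposition \ref{local} ii) and Taylor's formula give
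\[
|M(\zeta)|\le2L|\Delta_j(\zeta)|,\qquad|M(R_s\zeta)-M(\zeta)|\le2L|\Delta_j(\zeta)|\,(e^{mr_0/\lambda}-1)\le\tfrac14|\Delta_j(\zeta)| .
\]
The choice $M=\Delta_j$ gives the first claim. It follows that $|M(R_s\zeta)|\le3L|\Delta_j(\zeta,s)|$. The second claim is then Lemma \ref{injective} in the Appendix, with $\Lambda=3mL$.
\end{proof}

\subsection{Sobolev norms}

Fix a Gevrey cutoff $\psi:\R\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, with $|\psi^{(r)}|\le(Cr^2)^r$ for $r\ge1$. With the convention $\psi(+\infty)=0$, define
\[
\chi(\zeta,s)=\psi\Big(\frac{4|s|^2}{\tau^2}\Big)\prod_{j=1}^m\psi\Big(\frac{S_j(\zeta)}{L^2\Delta_j(\zeta)^2}\Big),\qquad\kappa(s)=\prod_{i=1}^m\Big(\frac{1+\cos s_i}2\Big)^J,\qquad I=\int_{[-\pi,\pi]^m}\kappa .
\]
Under the probability density $\kappa/I$, the mean of $|s|^2$ is at most $Cm/J$. We choose a moderate integer $J$ such that $|s|\le\tau/2$ with probability at least $1-\eps$. Then $\log(1/I)$ is moderate.

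For $w\in\R^m$, let $\cU_w$ be the set of $\zeta\in\cU$ for which $G(\zeta,s)=w$ has a solution in $(-\tau,\tau)^m$. By Lemma \ref{chart} and the implicit function theorem, $\cU_w$ is open, and the solution $s=s_w(\zeta)$ is unique and real analytic. On $\cU_w$ we evaluate the following functions at $(\zeta,s_w(\zeta))$:
\begin{equation}\label{family}
a=\frac{\omega_0\,\kappa\,\sin(\pi\chi/2)}{|\Delta|},\qquad u_i=a\cos s_i,\qquad v_i=a\sin s_i,\qquad g=\frac{\omega_0a}\Delta,\qquad c=\cos(\pi\chi/2).
\end{equation}
Outside $\cU_w$ we put $a=u_i=v_i=g=0$ and $c=1$. We write $a_w$ when the dependence on $w$ matters.

The function $a$ is a localized density. The functions $u_i,v_i$ record the solution, $g$ records its non-degeneracy, and $c$ records that the cutoff is at most $1$.

\begin{lemma}\label{smooth}
The $2m+3$ functions \eqref{family} satisfy $R(A)$, with a moderate $A$ independent of $w$.
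\end{lemma}

\begin{proof}
The functions take values in $[-1,1]$. The set of $\zeta$ such that $G(\zeta,s)=w$ for some $s$ with $(\zeta,s)\in\operatorname{supp}\chi$ is closed. It is contained in $\cU_w$ because $S_j>0$. The functions are constant outside this set, so they are $C^\infty$. It remains to bound their derivatives at a fixed $(\zeta,\zeta')$ with $\zeta\in\cU_w$ and $W<\infty$.

\textbf{Step 1.} The functions $Q_j(\theta,s)=Q_j(R_s\zeta_\theta,R_s\zeta'_\theta)$ are entire. For complex $|s|_\infty\le r_0$ and $|\theta|\le1/W$, Proposition \ref{local} ii) gives
\begin{align*}
|Q_j(\theta,s)|&\le We^{W|\theta|}e^{mr_0/\lambda}S_j^{1/2}\le7LW|\Delta_j(\zeta)|,\\
|Q_j(\theta,s)-Q_j(0,s)|&\le W(e^{W|\theta|}-1)e^{mr_0/\lambda}S_j^{1/2}\le4LW^2|\theta|\,|\Delta_j(\zeta)| .
\end{align*}
Put $\theta_0=r_0/(30LW^2)$. Together with Lemma \ref{chart}, this gives $|\Delta_j(\zeta_\theta,s)|\ge\frac12|\Delta_j(\zeta)|$ for $|\theta|\le\theta_0$.

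For small real $\theta$, the function $s(\theta)=s_w(\zeta_\theta)$ solves
\[
s'(\theta)=-\big(D_sG(\zeta_\theta,s)\big)^{-1}\,\partial_\theta G(\zeta_\theta,s).
\]
By Cramer's rule, each component of the right side is, up to sign, a component of $Q_m(\theta,s)$ divided by $\Delta(\zeta_\theta,s)$. So it is holomorphic and bounded by $14LW$ on the polydisc. We have $|s(0)|_\infty<r_0/2$ and $14LW\theta_0<r_0/2$. Hence $s(\theta)$ extends holomorphically to $|\theta|<\theta_0$, with $|s(\theta)|_\infty<r_0$.

\textbf{Step 2.} On this disc, Proposition \ref{local} iii) gives $|S_j(\zeta_\theta)|\le3S_j(\zeta)$. The functions
\[
\frac{S_j(\zeta_\theta)}{L^2\Delta_j(\zeta_\theta)^2},\qquad\frac4{\tau^2}\sum_is_i(\theta)^2,\qquad\frac{\omega_0}{\Delta(\zeta_\theta,s(\theta))},\qquad\cos s_i(\theta),\qquad\sin s_i(\theta)
\]
are therefore holomorphic and bounded by a moderate number $A_0\ge1$. If $h$ is one of them, Cauchy's estimates give $|h^{(r)}(0)|\le(rA_0/\theta_0)^r$ and
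\[
|(\psi\circ h)^{(r)}(0)|\le\frac{r!}{\theta_0^r}\sum_{k=1}^r\frac{(Ck^2)^k}{k!}(2A_0)^k\le\Big(\frac{Cr^2A_0}{\theta_0}\Big)^r .
\]
Put $W_*=CmA_0/\theta_0$. By the product rule, the $r$-th derivative of $\chi(\zeta_\theta,s(\theta))^k$ at $0$ is at most $(kr^2W_*)^r$ in absolute value. We expand the sine and cosine in power series and use $k^r\le r!\,e^k$. This bounds the $r$-th derivatives of $\sin(\pi\chi/2)$ and $\cos(\pi\chi/2)$ by $(Cr^3W_*)^r$.

The sign of $\Delta$ is locally constant. So each function in \eqref{family} is a product of a moderate number of factors which are bounded by $1$ and satisfy this last estimate. We conclude by the product rule, since $W_*$ is a moderate multiple of $W^2$ and $\|W^2\|_p\le Cm^2p/\lambda^2$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $\cW=\{w:|w|_\infty\le\sqrt{m/\eps}\}$, so that $\gamma(F\notin\cW)\le\eps$. For $w\in\cW$ we bound the density of $F(Y_\sigma)$ from below by the $P$-expectation of a polynomial. We then integrate in $w$.

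\subsection{The identities}

The functions $G_l$, $\Delta$ and $\kappa$ are trigonometric polynomials in $s$, of total degrees at most $d$, $md$ and $mJ$. Their Fourier coefficients are polynomials in $\zeta$. In each Fourier expansion we replace $e^{ik_js_j}$ by $(x_j+i\operatorname{sgn}(k_j)x_j')^{|k_j|}$ and take the real part. This defines real polynomials $G_l(\zeta;x,x')$, $\Delta(\zeta;x,x')$ and $\kappa(x,x')$. They agree with the original functions at $x_j=\cos s_j$, $x_j'=\sin s_j$.

Let $R_0=2m(d+J)$. The following $2m+2$ expressions are polynomials in $(\zeta,a,u,v,g,c)$:
\begin{gather}
u_i^2+v_i^2-a^2,\label{i1}\\
a^{R_0}\big(G_l(\zeta;u/a,v/a)-w_l\big),\label{i2}\\
a^{R_0}\big(g\,\Delta(\zeta;u/a,v/a)-\omega_0a\big),\label{i3}\\
a^{R_0}\big(a^2\Delta(\zeta;u/a,v/a)^2-\omega_0^2(1-c^2)\,\kappa(u/a,v/a)^2\big).\label{i4}
\end{gather}
They are identities of degree $R_0+2$ for the family \eqref{family}. Where $a>0$ this follows from the definitions. Where $a=0$ we also have $u=v=0$, and every monomial vanishes.

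Let $V(\zeta)$ be the sum of the absolute values of the Fourier coefficients of $G_1,\dots,G_m$ and $\Delta$. For every $s$ we have $\|G_l(\cdot,s)\|_2\le1$ and $\|\partial_{s_i}G_l(\cdot,s)\|_2\le d$. By (G1) and H\"older's inequality, $\log\|V\|_{16}$ is moderate. So is $\log\|H\|$ for each identity $H$ above, uniformly in $w\in\cW$. We fix $\Theta$, with $\log\Theta$ moderate, such that
\[
\Theta\ge\max\big\{10,\ 1+\delta,\ 1/\eps,\ 1/\omega_0,\ 1/I,\ \operatorname{vol}\cW,\ \|V\|_4,\ \|H\|\big\}
\]
for all these $H$, and we put $t=\Theta^{-20}$.

We apply Proposition \ref{transfer} to the family \eqref{family}. The parameter $\ell$ is moderate. It is chosen last, and large enough for the finitely many requirements below. The resulting $K$ is moderate, so \eqref{degree} ensures $D\ge4K$. We denote the approximating polynomials by $\hat a=\hat a_w,\hat u_i,\hat v_i,\hat g,\hat c$. They are measurable in $w$, because $\Pi$ does not depend on $w$.

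Let $E_w$ be the event that $V,|\hat a|,|\hat g|\le1/t$ and that all the expressions \eqref{i1}--\eqref{i4}, evaluated at these polynomials, are at most $\Theta e^{-\ell}$ in absolute value. By Proposition \ref{transfer} and \eqref{basic},
\begin{equation}\label{failure}
P(E_w^c)\le(2m+2)\Theta e^{-\ell}+3\Theta^2t\le4\Theta^2t .
\end{equation}

\subsection{Non-degeneracy under $P$}

Define
\[
n_w(\zeta)=\sum_{s\in[-\pi,\pi)^m:\ G(\zeta,s)=w,\ \Delta(\zeta,s)\ne0}\frac{\kappa(s)}{|\Delta(\zeta,s)|}.
\]

\begin{lemma}\label{root}
On $E_w$ we have $\hat a_w\le\omega_0n_w+t$.
\end{lemma}

\begin{proof}
We may assume $\hat a>t$. We write $\mathfrak e$ for any quantity bounded in absolute value by $e^{A_1-\ell}$, where $A_1$ is moderate and does not depend on $\ell$.

By \eqref{i1}, there is $\tilde s\in\R^m$ such that $\hat u_i/\hat a=\cos\tilde s_i+\mathfrak e$ and $\hat v_i/\hat a=\sin\tilde s_i+\mathfrak e$. We divide \eqref{i2}--\eqref{i4} by $\hat a^{R_0}\ge t^{R_0}$. In \eqref{i4} we use $\hat c^2\ge0$. We then replace $(\hat u/\hat a,\hat v/\hat a)$ by $(\cos\tilde s,\sin\tilde s)$, using $V,|\hat a|,|\hat g|\le1/t$. This gives
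\[
G(\zeta,\tilde s)=w+\mathfrak e,\qquad\hat g\,\Delta(\zeta,\tilde s)=\omega_0\hat a+\mathfrak e,\qquad\hat a^2\Delta(\zeta,\tilde s)^2\le\omega_0^2\kappa(\tilde s)^2+\mathfrak e .
\]
For $\ell$ large, the second relation yields $|\Delta(\zeta,\tilde s)|\ge\omega_0t^2/2$.

By Cramer's rule and $V\le1/t$, both $\|D_sG(\zeta,\tilde s)^{-1}\|$ and $\sup_s\|D_s^2G(\zeta,s)\|$ are at most some $M\ge1$. Here $\log M$ is moderate and independent of $\ell$. For $\ell$ large, the residual $r=|G(\zeta,\tilde s)-w|$ is at most $1/(4M^3)$. The map
\[
s\mapsto s-D_sG(\zeta,\tilde s)^{-1}(G(\zeta,s)-w)
\]
is then a contraction of the closed ball of center $\tilde s$ and radius $2Mr$ into itself. Its fixed point $s^*=\tilde s+\mathfrak e$ solves $G(\zeta,s^*)=w$. For $\ell$ large we get $|\Delta(\zeta,s^*)|\ge\omega_0t^2/4$, and the third relation gives
\[
\hat a^2\le\Big(\frac{\omega_0\kappa(s^*)}{\Delta(\zeta,s^*)}\Big)^2+\mathfrak e\le(\omega_0n_w)^2+t^2 .\qedhere
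\]
\end{proof}

By \eqref{basic} we have $(\E_P\hat a_w^2)^{1/2}\le2\Theta$. Lemma \ref{root}, \eqref{failure} and the Cauchy--Schwarz inequality then give
\begin{equation}\label{density}
\E_P\hat a_w\le\omega_0\E_Pn_w+t+4\Theta^2\sqrt t\le\omega_0\E_Pn_w+5\Theta^{-8},\qquad w\in\cW .
\end{equation}

\subsection{Conclusion}

Let $\varphi:\R^m\to[0,1]$ be a Borel function. We put
\[
q_\varphi=\frac1{\omega_0I}\int_\cW\varphi(w)\hat a_w\,dw,\qquad f_\varphi=\frac1{\omega_0I}\int_\cW\varphi(w)a_w\,dw,\qquad\bar f=\frac1I\int_{[-\pi,\pi]^m}\varphi(G(\zeta,s))\kappa(s)\,ds .
\]
The function $q_\varphi$ is a polynomial of degree at most $K$. The area formula gives $I^{-1}\int\varphi(w)n_w\,dw\le\bar f$. We integrate \eqref{density} and use \eqref{laws}:
\begin{equation}\label{lower}
\E_Pq_\varphi\le\E_P\bar f+5\Theta^{-5}\le\E\varphi(F(Y_\sigma))+\eps .
\end{equation}

It remains to study $q_\varphi$ under $\gamma$. For $\ell$ large, $\|q_\varphi-f_\varphi\|_2\le\Theta^3e^{-\ell}\le\eps$. Lemma \ref{chart} allows the change of variables $w=G(\zeta,s)$, which gives
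\[
f_\varphi=\frac1I\int_{[-\pi,\pi]^m}(\varphi1_\cW)(G(\zeta,s))\,\sin\big(\pi\chi(\zeta,s)/2\big)\,\kappa(s)\,ds .
\]
So $0\le\bar f-f_\varphi\le1$. By \eqref{good} and the choices of $J$ and $\cW$, we have $\E_\gamma(\bar f-f_\varphi)\le3\eps$. Hence $\|q_\varphi-\bar f\|_2\le3\sqrt\eps$.

By \eqref{laws} and Jensen's inequality, $\E_\gamma\bar f=\E\varphi(F(Z))$ and $\Var_\gamma\bar f\le\Var\varphi(F(Z))$. We apply $M(D,\delta)$ to $q_\varphi$ and combine it with \eqref{lower}:
\[
\E\varphi(F(Y_\sigma))\ge\E\varphi(F(Z))-\delta\big(\Var\varphi(F(Z))\big)^{1/2}-4(1+\delta)\sqrt\eps .
\]
The same inequality for $1-\varphi$ gives the opposite bound. Finally we replace $\eps$ by $\eps^2/(16(1+\delta)^2)$, which only changes the constant in \eqref{degree}. This proves \eqref{result}. The total variation estimate follows from $\Var\varphi(F(Z))\le1/4$. \qed

\section{Appendix}

\subsection{The injectivity lemma}

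The following is a quantitative local univalence criterion in terms of minors, in the spirit of \cite{GN}. It requires no bound on the condition number of the Jacobian matrix, which can be exponentially large in our application.

\begin{lemma}\label{injective}
Let $G$ be a smooth map from a neighbourhood of $[-r_0,r_0]^m$ to $\R^m$, and let $\Lambda\ge1$. Suppose that the leading principal minors $\Delta_1,\dots,\Delta_m$ of $DG$ do not vanish on the cube. Suppose also that every minor obtained from $\Delta_j$ by replacing one column with a column of index greater than $j$ is at most $\Lambda|\Delta_j|/m$ in absolute value. Then $G$ is injective on $[-\tau,\tau]^m$, where $\tau=r_0/(8\Lambda^2)$.
\end{lemma}

\begin{proof}
Suppose that two points of the small cube have the same image $w$. After a translation they are $0$ and $s^*$, with $|s^*|_\infty\le2\tau$, and the hypotheses hold on $|s|_\infty\le r_0/2$. Let $Z_j$ be the subset of this cube where $G_l=w_l$ for all $l\le j$.

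By the implicit function theorem and Cramer's rule, $Z_j$ is locally a graph $s_{\le j}=h(s_{>j})$. The derivative of $h$ has norm at most $\Lambda$ for the supremum norm. We continue the graph from $0$ along rays, by solving the corresponding differential equation. This gives a smooth function $h_j$ on $|s_{>j}|_\infty<r_0/(2\Lambda)$, with $|h_j(s_{>j})|_\infty\le\Lambda|s_{>j}|_\infty$, whose graph $\Sigma_j$ lies in $Z_j$. Here $\Sigma_0$ is a cube and $\Sigma_m=\{0\}$.

We prove by induction that $s^*\in\Sigma_j$. This is clear for $j=0$. Suppose that $s^*\in\Sigma_{j-1}$, and consider the path
\[
p(t)=\big(h_j(ts^*_{>j}),\,ts^*_{>j}\big),\qquad0\le t\le1 .
\]
It lies in $Z_{j-1}$, starts at $0$, and satisfies $|p(t)|_\infty\le2\Lambda\tau<r_0/(2\Lambda)$. By local uniqueness, the set of $t$ with $p(t)\in\Sigma_{j-1}$ is open. It is also closed, so $p(1)\in\Sigma_{j-1}$.

The points $p(1)$ and $s^*$ of $\Sigma_{j-1}$ have the same coordinates $s_{>j}$ and the same value of $G_j$. Along $\Sigma_{j-1}$, the derivative of $G_j$ in $s_j$ is $\Delta_j/\Delta_{j-1}\ne0$, where $\Delta_0=1$. Hence $s^*=p(1)\in\Sigma_j$. For $j=m$ we obtain $s^*=0$.
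\end{proof}

\end{document}
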